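\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Chow}{\operatorname{Chow}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}

\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Curves on very general cyclic covers]{Rational and elliptic curves on very general cyclic covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how tangent a rational or elliptic curve can be to a very general hypersurface $X$ of degree $d$ in $\PP^n$. We prove that such a curve of degree $e$, not lying in $X$, either is a rational normal curve or has at least $(d-n-c)e$ points over $X$ on its normalization, where $c$ is an absolute constant. Vojta's conjecture predicts the coefficient $d-n-1$, and the known coefficient was $d-2n$. We deduce that on a very general cyclic cover of $\PP^n$ with canonical class $\kappa H$ and $\kappa\geq c+2$, the rational and elliptic curves have bounded degree. In particular they are not Zariski dense, as Lang conjectured. For double covers, this lowers the required branch degree from about $4n$ to $2n+O(1)$.
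\end{abstract}

\maketitle

\section{Introduction}

Varieties of general type are expected to contain few curves of low genus. Lang \cite{Lang} conjectured that their rational and elliptic curves are never Zariski dense. No single family of such curves can sweep out the variety, so the difficulty is to control infinitely many families at once. For very general hypersurfaces of general type, Voisin \cite[Conjecture 3.9]{Voisin03} conjectured that the rational curves have bounded degree. The same problem arises for the other basic class of examples, the cyclic covers of projective space.

\begin{question}\label{q-main}
Let $Y\to\PP^n$ be a cyclic cover branched along a very general hypersurface. If $Y$ is of general type, do the rational and elliptic curves on $Y$ have bounded degree? Do they at least lie in a proper closed subset?
\end{question}

Suppose that the cover has degree $m$ and that the branch locus $X$ has degree $d$. Writing $H$ for the pullback of the hyperplane class, we have
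\[ K_Y=\kappa H,\qquad \kappa=\Bigl(1-\frac1m\Bigr)d-n-1. \]
For an integral curve $C\not\subset X$ of degree $e$ and geometric genus $g$, let $i(C,X)$ be the number of points of the normalization of $C$ lying over $X$. If $C$ is the image of a rational or elliptic curve on $Y$, then $i(C,X)\leq de/m+2$. Question \ref{q-main} therefore calls for a lower bound on $i(C,X)$ with a nearly optimal coefficient of $e$. The geometric form of Vojta's conjecture \cite[Conjecture 25.3]{Vojta} predicts the coefficient $d-n-1-\epsilon$, away from a proper closed subset.

Building on work of Clemens \cite{Clemens}, Ein \cite{Ein} and Voisin \cite{Voisin96}, Chen \cite{Chen} and Pacienza and Rousseau \cite{PR} prove that for very general $X$,
\begin{equation}\label{eq-chen}
2g-2+i(C,X)\geq (d-2n)e .
\end{equation}
Roulleau and Rousseau \cite{RR} apply this inequality to cyclic covers. It answers Question \ref{q-main} when $\kappa\geq n$, where $Y$ has no rational or elliptic curves at all. Chen, Riedl and Yeong \cite{CRY} obtain a positive coefficient for $d=2n$ outside a proper closed subset, and they point out that it is just too small to apply to cyclic covers. Abe \cite{Abe} proves an inequality over function fields for $d>\frac{3n+3}{2}$, in which the coefficient of the degree is $1$. For Voisin's conjecture itself, Riedl and Yang \cite{RY} and Coskun and Riedl \cite{CRclustered} show that $X$ contains no rational curves other than lines when $d$ is at least about $\frac{3n}{2}$.

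In this paper, we replace $2n$ by $n$ plus an absolute constant for rational and elliptic curves, in every degree $d$. This answers Question \ref{q-main} for all $n$ and $m$, apart from a finite set of values of $\kappa$ that is independent of $n$ and $m$.

\begin{theorem}\label{thm-intro}
Let $X$ be a very general hypersurface of degree $d$ in $\PP^n_{\CC}$, and let $c=10^6$.
\begin{enumerate}
\item (cf.\ Theorem \ref{thm-contact}) Let $C\not\subset X$ be an integral curve of degree $e$ and geometric genus at most $1$. Then either
\[ i(C,X)\geq (d-n-c)e, \]
or $C$ is a rational normal curve and $i(C,X)\geq (d-n-1)e-n+3$.
\item (cf.\ Corollary \ref{cor-cyclic}) Let $Y\to \PP^n$ be a cyclic cover branched along $X$ with $\kappa\geq c+2$. Then every rational or elliptic curve on $Y$ maps onto a rational normal curve of degree at most $\frac{n-1}{\kappa}$. In particular, these curves lie in a proper closed subset of $Y$.
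\end{enumerate}
\end{theorem}

Here a rational normal curve is an integral curve of degree $e$ spanning a $\PP^e$. A double cover is of general type when $d\geq 2n+4$. Inequality \eqref{eq-chen} applies to it when $d\geq 4n+2$, and Theorem \ref{thm-intro} applies when $d\geq 2n+2c+6$. Corollary \ref{cor-orbifold} gives the same degree bound for Campana orbifolds. We have not tried to optimize $c$, and our bound improves on \eqref{eq-chen} only for $n>c$. We do not treat the values $\kappa\leq c+1$, or curves of higher genus.

The proof rests on the variational method of \cite{Clemens,Ein,Voisin96,Chen,PR}: since the curve deforms with $X$, its normal sheaf controls its contact with $X$. As Beheshti and Riedl \cite{BR} do for rational surfaces, we use global generation to bound Euler characteristics of twists of the normal sheaf. We apply this to the curve itself and to two lifts of it. The first lift goes to a flag variety. It extends the associated lines and scrolls of \cite{Voisin96,Pacienza,ClemensRan,CRquintic} to linear spaces of any dimension. Section \ref{sec-normal} sets up these bounds. In Section \ref{sec-hyperplane}, we combine them with Castelnuovo's method to show that a curve with too much contact has a very small Hilbert function. In Section \ref{sec-surface}, we deduce that it lies on a surface swept out by curves of low degree. This gives the second lift, to a Chow variety, which leads to a contradiction. Section \ref{sec-covers} contains the applications.

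\section{Normal sheaves of lifted curves}\label{sec-normal}

We work over $\CC$, with $n\geq 2$. Let $S_t$ be the space of forms of degree $t$ on $\PP^n$. We fix $X=V(F)$, where the coefficients of $F\in S_d$ are algebraically independent over $\QQ$. This is the only generality assumption that we need.

From now on, $C$ is a smooth projective curve of genus $g\leq 1$, and $f\colon C\to\PP^n$ is birational onto a curve of degree $e$. We write $H$ for any pullback of the hyperplane class. If $f(C)\not\subset X$, the \emph{contact divisor} of $f$ is
\[ R=f^*X-(f^*X)_{\mathrm{red}}, \]
so that $\deg R=de-i(f(C),X)$. We will also need to handle curves inside the branch locus. If $f(C)\subset X$, we let $R$ be any effective divisor of degree $de$.

For an integer $b\geq1$, let $B_b$ be a general line bundle of degree $b+g-1$ on $C$. Thus $h^0(B_b)=b$ and $h^1(B_b)=0$. For a coherent sheaf $Q$ on $C$, set
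\[ \chi_b(Q)=\chi(Q\otimes B_b)=\deg Q+b\rk Q, \]
where the degree includes the length of the torsion. If $Q$ is globally generated, we have the following three facts, which we use throughout.
\begin{itemize}
\item The degree of $Q$ is at least the length of its torsion, so it is nonnegative.
\item Every subsheaf of $Q$ has degree at most $\deg Q$.
\item We have $h^0(Q\otimes B_b)=\chi_b(Q)$.
\end{itemize}

We define $u(t,b)$ and $v(b)$ to be the ranks of the maps
\[ S_t\otimes H^0(B_b)\to H^0(B_b(tH)),\qquad S_d\otimes H^0(B_b)\to H^0(B_b(dH)|_R), \]
respectively. By the third fact, $u(t,b)\leq\chi_b(Q)$ whenever the evaluation map $S_t\otimes\OO_C\to\OO_C(tH)$ factors through a quotient $Q$ of $S_t\otimes\OO_C$. Likewise, $v(b)\leq \chi_b(Q)$ whenever $S_d\otimes \OO_C\to\OO_R(dH)$ factors through a quotient $Q$.

Our first result supplies such quotients. It is a version of the standard variational argument, and we include the proof because we need it for arbitrary lifts of $f$.

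\begin{proposition}\label{prop-variation}
Let $\pi\colon Z\to\PP^n$ be a morphism of smooth projective varieties defined over $\QQ$, and let $\phi\colon C\to Z$ satisfy $\pi\circ\phi=f$. Then there is a sheaf $\cT$ with $T_C\subset\cT\subset\phi^*T_Z$ that has the following properties.
\begin{enumerate}
\item The sheaf $N=\cT/T_C$ is a quotient of $S_d\otimes\OO_C$, and the evaluation map $S_d\otimes\OO_C\to\OO_R(dH)$ factors through $N$.
\item Let $Z_0\subset Z$ be a closed subset containing $\phi(C)$, and let $q\colon Z\to Z'$ be a morphism to a smooth variety, all defined over $\QQ$. Then the image of $\cT\to(q\circ\phi)^*T_{Z'}$ has rank at most $\dim q(Z_0)$. The rank of its kernel is at most the largest dimension of a fiber of $q|_{Z_0}$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $f(C)\not\subset X$, write $f^*X=\sum m_ip_i$. The curve $C$, the map $\phi$, the points $p_i$ and the form $F$ are defined over a subfield of $\CC$ that is finitely generated over $\overline{\QQ}$. Choose a smooth $\overline{\QQ}$-variety $U$ with this function field, and let $o\in U(\CC)$ be the point given by the inclusion of the field in $\CC$. After shrinking $U$, we get a smooth family of curves $\cC\to U$, a morphism $\Phi\colon\cC\to Z$, disjoint sections $\sigma_i$, and a morphism $U\to S_d$, $y\mapsto F_y$, which recover our data over $o$. We may assume that the pullback $\theta$ of $F_y$ along $\pi\circ\Phi$ has divisor $\sum m_i\sigma_i$. If $f(C)\subset X$, then $\theta=0$ instead.

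The morphism $U\to S_d$ is dominant, because the coefficients of $F$ are algebraically independent. Shrinking $U$ again, we may assume that it is smooth. Choose a splitting $S_d\subset T_{U,o}$ of its differential. The preimage $\cE$ of $S_d\otimes\OO_C$ in $T_{\cC}|_C$ fits into an exact sequence
\[ 0\to T_C\to\cE\to S_d\otimes\OO_C\to0 .\]
Let $\cT=d\Phi(\cE)$. Since $\phi$ is nonconstant, $T_C$ injects into $\cT$, and $N$ is a quotient of $S_d\otimes\OO_C$.

A local section $G$ of the kernel of $S_d\otimes\OO_C\to N$ lifts to a local section $\xi$ of $\cE$ with $d\Phi(\xi)=0$. In affine coordinates on $\PP^n$, the chain rule gives $\xi(\theta)=G\circ f$. Since $\theta$ vanishes to order $m_i$ along $\sigma_i$, its derivative $\xi(\theta)$ vanishes to order at least $m_i-1$ at $p_i$. If $\theta=0$, then $\xi(\theta)=0$. In both cases $G\circ f$ vanishes on $R$, which proves (1).

For (2), note that no proper closed subset of $\cC$ defined over $\overline{\QQ}$ contains $C$. Hence $\Phi(\cC)\subset Z_0$. For the same reason, at a general point of $C$ the differentials of $\Phi$ and $q\circ\Phi$ have ranks $\dim\Phi(\cC)$ and $\dim q(\Phi(\cC))$. The second number is at most $\dim q(Z_0)$, and the difference is at most the largest fiber dimension of $q|_{Z_0}$. Since $\cT$ lies in the image of $d\Phi$, both bounds follow.
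\end{proof}

To choose a good lift, we compute $u(t,b)$ from a Harder--Narasimhan filtration. Let $M_t$ be the kernel of $S_t\otimes\OO_C\to\OO_C(tH)$. Let $K_{t,b}\subset M_t$ be the step of its Harder--Narasimhan filtration that collects the slopes greater than $-b$.

\begin{lemma}\label{lem-HN}
We have $S_1\cdot K_{t,b}\subset K_{t+1,b}$ and
\[ u(t,b)=\chi_b\bigl((S_t\otimes\OO_C)/K_{t,b}\bigr). \]
\end{lemma}

\begin{proof}
Multiplication by a linear form is a map $M_t\to M_{t+1}$, so it respects the filtrations by slope. This gives the first claim.

Let $E$ be a semistable bundle of slope $\mu$. Since $g\leq1$ and $B_b$ is general, we have $H^1(E\otimes B_b)=0$ if $\mu>-b$, and $H^0(E\otimes B_b)=0$ if $\mu\leq -b$. Therefore $h^0(M_t\otimes B_b)=\chi_b(K_{t,b})$. The formula follows, since $u(t,b)=b\dim S_t-h^0(M_t\otimes B_b)$.
\end{proof}

\begin{corollary}\label{cor-v}
For every $b\geq1$, the following hold.
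\begin{enumerate}
\item We have $v(b)\leq(n+1)e+(n-1)b$.
\item If $S_1\otimes\OO_C\to\OO_C(H)$ factors through a locally free quotient $E$ of rank $r+1$, then
\[ v(b)\leq n\deg E+(r+1)e+2g-2+b\bigl((r+1)n-r^2-1\bigr). \]
\item We have $v(b)\leq (n+e/b)\,u(1,b)$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $T_Z$ is globally generated, Proposition \ref{prop-variation} gives
\[ v(b)\leq\chi_b(N)\leq\deg\phi^*T_Z+2g-2+b(\dim Z-1). \]
Taking $Z=\PP^n$ proves (1).

For (2), let $Z$ be the variety of pointed $r$-planes in $\PP^n$, which has dimension $(r+1)n-r^2$. The quotients $S_1\otimes\OO_C\to E\to\OO_C(H)$ define a lift $\phi$ of $f$. The tangent bundle of the Grassmannian has degree $(n+1)\deg E$ on $C$, and the relative tangent bundle of $Z$ over the Grassmannian has degree $(r+1)e-\deg E$. This proves (2).

For (3), take $E=(S_1\otimes\OO_C)/K_{1,b}$. By Lemma \ref{lem-HN}, we have $u(1,b)=\deg E+b(r+1)$. So (2) gives $v(b)\leq n\,u(1,b)+(r+1)e$, and $r+1\leq u(1,b)/b$.
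\end{proof}

\section{Hyperplane sections}\label{sec-hyperplane}

We now compare $v(b)$ with $\deg R$. Let $D\subset C$ be a general hyperplane section, which consists of $e$ distinct points. For $t\geq0$, let $h(t,b)$ be the rank of
\[ S_t\otimes H^0(B_b)\to H^0(B_b(tH)|_D). \]
The next lemma is Castelnuovo's argument \cite[Chapter III]{ACGH}, with an extra twist by $B_b$. It does not involve $X$. It holds for any morphism from $C$ to a projective space that is birational onto a curve of degree $e$, and any effective divisor $R$ of degree at most $de$.

\begin{lemma}\label{lem-castelnuovo}
The function $h$ is nondecreasing in each variable, and the following hold for every integer $j\geq1$.
\begin{enumerate}
\item For $t\geq 1$, we have $u(t-1,b)+h(t,b)\leq u(t,b)\leq b+t\,h(t,b)$.
\item We have $h(jt,jb)\geq\min\{e,\ j(h(t,b)-1)+1\}$.
\item We have $\deg R\leq v(b)+\sum_{t=1}^d(e-h(t,b))$.
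\item If $h(t,b)\geq e/j+1$, then $\deg R\leq v(jb)+jte$.
\end{enumerate}
\end{lemma}

\begin{proof}
Monotonicity follows by multiplying by a section that vanishes nowhere on $D$. Let $V_t\subset H^0(B_b(tH))$ be the image of $S_t\otimes H^0(B_b)$. The equation of $D$ embeds $V_{t-1}$ in the kernel of the restriction of $V_t$ to $D$. This gives the first inequality in (1). For the second, restrict $V_t$ to $t$ general hyperplane sections. Each restriction has rank $h(t,b)$, and their common kernel embeds in $H^0(B_b)$.

The monodromy group of the general hyperplane section is the full symmetric group \cite[Chapter III, \S1]{ACGH}. So any $h(t,b)$ points of $D$ impose independent conditions on $V_t$. Take a set of at most $j(h(t,b)-1)+1$ points of $D$, and let $p$ be one of them. Divide the others into $j$ sets of at most $h(t,b)-1$ points. For each set, choose an element of $V_t$ that vanishes on it but not at $p$. The product of these elements separates $p$ from the other points. If $g=1$, then $B_b^{\otimes j}$ is a general line bundle of degree $jb$. If $g=0$, it is $B_{jb-j+1}$. In both cases (2) follows.

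The line bundle $B_b(dH-R)$ has degree at least $g$, so it has no $H^1$. Hence $H^0(B_b(dH))$ surjects onto $H^0(B_b(dH)|_R)$, and $\deg R-v(b)$ is at most the codimension $b+de-u(d,b)$ of $V_d$. Since $u(0,b)=b$, part (3) follows from (1).

Under the hypothesis of (4), part (2) gives $h(jt,jb)=e$. Now apply (3) with $jb$ in place of $b$. At most $jt$ terms of the sum are nonzero, and each is at most $e$.
\end{proof}

This is enough to handle curves of degree at most $n$.

\begin{proposition}\label{prop-lowdegree}
If $e\leq n$ and $\deg R\geq(n+2)e$, then $f(C)$ is a rational normal curve and $\deg R\leq(n+1)e+n-3$.
\end{proposition}

\begin{proof}
Suppose that $f(C)$ spans a linear space of dimension $r=e-j$, where $j\geq0$. Corollary \ref{cor-v}(2), with $E$ trivial of rank $r+1$, gives
\[ v(1)\leq (n+1)e+n+2g-3-j(n-e)-j^2 .\]
The function $h(t,1)$ is the Hilbert function of the $e$ points $f(D)$. It equals $r$ at $t=1$ and increases strictly until it reaches $e$. Thus $\sum_{t\geq1}(e-h(t,1))\leq j(j+1)/2\leq j^2$. By Lemma \ref{lem-castelnuovo}(3),
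\[ \deg R\leq(n+1)e+n+2g-3-j(n-e). \]
If $j\geq1$, the right side is less than $(n+2)e$. So $j=0$, which means that $f(C)$ is a rational normal curve and $g=0$.
\end{proof}

It remains to rule out curves of high degree with large contact. From here until Theorem \ref{thm-contact}, we assume that
\begin{equation}\label{eq-assumption}
e\geq n\qquad\text{and}\qquad \deg R>(n+10^6)e .
\end{equation}
The line bundle $B_e(-D)$ is general of degree $g-1$, so it has no sections and $h(0,e)=e$. Lemma \ref{lem-castelnuovo}(3) and Corollary \ref{cor-v}(1) then give $\deg R\leq v(e)\leq 2ne$. Hence \eqref{eq-assumption} forces $n>10^6$. It also forces $d>n$, since $\deg R\leq de$. We fix the integers
\[ a=\Bigl\lceil\frac{1000e}{n}\Bigr\rceil,\qquad s=\Bigl\lfloor\frac n{40}\Bigr\rfloor, \]
and note that $a\leq 1001e/n$ and $s\geq n/41$.

The image of $S_s\otimes H^0(B_a)$ lies in a space of dimension $a+se$. We show that it fills only a small part of this space.

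\begin{proposition}\label{prop-small}
We have $u(s,a)\leq a+se/16$.
\end{proposition}

\begin{proof}
Let $b=20a$, so that $nb\leq 20020e$ and $b\leq e/40$. If $h(1,b)\geq e/10+1$, then Lemma \ref{lem-castelnuovo}(4) and Corollary \ref{cor-v}(1) give
\[ \deg R\leq v(10b)+10e\leq(n+11)e+200200e, \]
contrary to \eqref{eq-assumption}. So by Lemma \ref{lem-castelnuovo}(1), we have $u(1,b)\leq b+e/10+1\leq e/5$. Since $e/b\leq n/4$, Corollary \ref{cor-v}(3) now yields
\[ v(20a)\leq \frac{ne}4 .\]

If $h(s,a)\geq e/20+1$, then Lemma \ref{lem-castelnuovo}(4) gives
\[ \deg R\leq v(20a)+20se\leq\frac{3ne}{4}, \]
again contrary to \eqref{eq-assumption}. Thus $h(s,a)<e/20+1\leq e/16$, and we conclude by Lemma \ref{lem-castelnuovo}(1).
\end{proof}

\section{Surfaces swept out by curves of low degree}\label{sec-surface}

We continue to assume \eqref{eq-assumption}, and we write $K_t=K_{t,a}$. Local sections of $K_t$ are forms of degree $t$ with coefficients in $\OO_C$. They define a closed subscheme $Z_t\subset C\times\PP^n$ that contains the graph of $f$. We will find a surface in some $Z_t$ by showing that a Hilbert function has maximal growth, a method developed in \cite{BGM}. We need the following case of the theorems of Macaulay and Gotzmann; see \cite{Gotzmann} and \cite[Theorems 4.2.10 and 4.3.3]{BH}.

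\begin{theorem}[Macaulay, Gotzmann]\label{thm-gotzmann}
Let $P$ be a polynomial ring over a field, and let $W\subset P_t$ be a subspace of codimension $r\leq t$. Then $P_1W$ has codimension at most $r$ in $P_{t+1}$. If equality holds, then $P_iW$ has codimension $r$ in $P_{t+i}$ for all $i\geq 0$.
\end{theorem}

\begin{proposition}\label{prop-surface}
For some $t$ with $s/2\leq t\leq s$, the scheme $Z_t$ contains an integral surface $\Sigma$ that contains the graph of $f$ and whose fibers over $C$ are curves of degree $k\leq n/2000$.
\end{proposition}

\begin{proof}
Let $x$ be a general linear form, and let $D$ be its divisor on $C$. For $1\leq t\leq s$, we may assume the following.
\begin{itemize}
\item[(i)] No irreducible component of $Z_t$ lies in $C\times V(x)$.
\item[(ii)] For $p\in D$, every irreducible component of $Z_t$ through $(p,f(p))$ contains the graph of $f$.
\end{itemize}
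Consider the globally generated sheaves
\[ A_t=(S_t\otimes\OO_C)/(K_t+xS_{t-1}\otimes\OO_C), \]
and let $r_t=\rk A_t$. Multiplication by $x$ gives an exact sequence
\[ 0\to (S_{t-1}\otimes\OO_C)/(K_t:x)\to(S_t\otimes\OO_C)/K_t\to A_t\to0 .\]
Since $x$ does not vanish on $f(C)$, we have $(K_t:x)\subset M_{t-1}$. So the first term has $\chi_a\geq u(t-1,a)$. By Lemma \ref{lem-HN}, it follows that $\chi_a(A_t)\leq u(t,a)-u(t-1,a)$. Summing and using Proposition \ref{prop-small}, we get
\[ \sum_{t=1}^s\chi_a(A_t)\leq\frac{se}{16}. \]

Call $t$ \emph{good} if $\chi_a(A_t)<e/2$. At most $s/8$ of the integers $1,\dots,s$ fail to be good. If $t$ is good, then the torsion of $A_t$ has length less than $e/2$, and
\[ r_t<\frac e{2a}\leq\frac n{2000}\leq\frac s{40}. \]
There is a good integer in $[s/4,s/2]$. By Lemma \ref{lem-HN}, the generic fibers of the $A_t$ are the graded pieces of a quotient of a polynomial ring. So Theorem \ref{thm-gotzmann} shows that $r_t$ is nonincreasing from that integer on, and it can drop at most $s/40$ times. There are at least $s/2-1$ integers $t$ in $[s/2,s-1]$, and for at most $s/4$ of them $t$ or $t+1$ fails to be good. We can therefore choose $t$ in this range such that $t$ and $t+1$ are good and $r_t=r_{t+1}=:r$.

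Let $C^\circ\subset C$ be the open set on which $A_t$ and $A_{t+1}$ are locally free. Its complement has fewer than $e$ points, so there is a point $p\in D\cap C^\circ$. At any point of $C^\circ$, the fiber of $K_t$ spans a space $W$ of forms of degree $t$ on $V(x)$, of codimension $r\leq t$. The multiples of $W$ in degree $t+1$ have codimension at least $r$, because $S_1K_t\subset K_{t+1}$. By Theorem \ref{thm-gotzmann}, $W$ cuts out a scheme of length $r$. Hence
\[ Z_t\cap(C^\circ\times V(x)) \]
is finite and flat of degree $r$ over $C^\circ$.

This scheme contains $(p,f(p))$, so by flatness it contains an irreducible curve through that point. Let $\Sigma$ be an irreducible component of $Z_t$ containing this curve, with its reduced structure. By (i), $\dim\Sigma\geq2$. By (ii), $\Sigma$ contains the graph of $f$. Finally, $\Sigma\cap(C^\circ\times V(x))$ is nonempty and finite over $C^\circ$, with fibers of length at most $r$. So $\dim\Sigma=2$, and the fibers of $\Sigma$ have degree $k\leq r\leq n/2000$.
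\end{proof}

Fix such a surface $\Sigma$, and let $\ell=H^2\cdot\Sigma$. We have $\ell>0$. Otherwise $\Sigma$ would map onto the curve $f(C)$, and this would give $k=e\geq n$.

The fibers of $\Sigma$ may be very singular, so we pass to a plane projection, where they have a single equation. Let $P_t\subset S_t$ be the space of forms of degree $t$ in three general linear forms. The center of the corresponding projection to $\PP^2$ misses the image of $\Sigma$ in $\PP^n$. The induced map $\bar f\colon C\to\PP^2$ is birational onto a curve of degree $e$, and $\Sigma$ maps birationally onto an integral surface $\overline\Sigma\subset C\times\PP^2$. This surface is defined by a section
\[ G\in P_k\otimes H^0(L), \]
where $L$ is a line bundle of degree $\ell$ on $C$. The forms of degree $t$ vanishing on $\overline\Sigma$ make up the subsheaf
\[ J_t=G\cdot P_{t-k}\otimes L^{-1}\subset P_t\otimes\OO_C. \]
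For a quotient $Q$ of $S_t\otimes\OO_C$, let $\overline Q$ be the image of $P_t\otimes\OO_C$ in $Q$ modulo the image of $J_t$.

\begin{lemma}\label{lem-bar}
We have $\deg\overline Q\leq\deg Q+\ell\rk Q$.
\end{lemma}

\begin{proof}
The image of $P_t\otimes\OO_C$ has degree at most $\deg Q$. The image of $J_t$ becomes globally generated after twisting by $L$, so its degree is at least $-\ell\rk Q$.
\end{proof}

\begin{corollary}\label{cor-ell}
We have $\ell\leq100e/n$.
\end{corollary}

\begin{proof}
Take $t$ as in Proposition \ref{prop-surface}, and let $Q=(S_t\otimes\OO_C)/K_t$. By Lemma \ref{lem-HN} and Proposition \ref{prop-small},
\[ \chi_a(Q)=u(t,a)\leq u(s,a)\leq \frac{se}{10}. \]
So $\deg Q\leq se/10$ and $\rk Q\leq sn/10^4\leq s^2/200$. Since $\Sigma\subset Z_t$, the intersection of $K_t$ with $P_t\otimes\OO_C$ lies in $J_t$. Hence $\overline Q=(P_t\otimes\OO_C)/J_t$. Using $t-k\geq s/2-s/40$, we find
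\[ \deg\overline Q=\binom{t-k+2}{2}\ell\geq\frac{s^2\ell}{10}. \]
Lemma \ref{lem-bar} now gives $s^2\ell/10\leq se/10+s^2\ell/200$. Therefore $\ell\leq2e/s\leq100e/n$.
\end{proof}

Let $\Lambda=V(x)$ be a general line in $\PP^2$, and let $\Gamma=\overline\Sigma\cap(C\times\Lambda)$. Since $\ell>0$, the surface $\overline\Sigma$ dominates $\PP^2$, so $\Gamma$ is an integral curve by Bertini's theorem. The projection $\rho\colon\Gamma\to C$ is finite and flat of degree $k$, and $\OO_\Gamma(H)$ has degree $\ell$.

We use $\Gamma$ to prove two estimates. The first bounds the contact from above. Let $\bar h$ and $\bar v$ be the functions $h$ and $v$ for the map $\bar f$ and the same divisor $R$.

\begin{lemma}\label{lem-upper}
If $b=\lfloor e/(2k)\rfloor$, then $\deg R\leq\bar v(3b)+3ke$.
\end{lemma}

\begin{proof}
Let $D=\bar f^{-1}(\Lambda)$. The $e$ points $(p,\bar f(p))$ with $p\in D$ lie on $\Gamma$. A nonzero section of $B_b\boxtimes\OO_\Lambda(k-1)$ cannot vanish on $\Gamma$, because $\Gamma$ has degree $k$ over $C$. By Corollary \ref{cor-ell}, the number of its zeros on $\Gamma$ is at most
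\[ kb+(k-1)\ell\leq \frac e2+\frac e{20}<e .\]
So it does not vanish at all of our $e$ points. It follows that
\[ \bar h(k-1,b)=kb\geq \frac e2-k\geq \frac e3+1. \]
Now apply Lemma \ref{lem-castelnuovo}(4) to $\bar f$, with $j=3$.
\end{proof}

The second estimate says that a quotient of large rank must have large degree.

\begin{lemma}\label{lem-lower}
If $W$ is a quotient of $(P_d\otimes\OO_C)/J_d$ of rank at least $kn/2$, then $\deg W\geq n^2\ell/25$.
\end{lemma}

\begin{proof}
We first claim that every quotient $W'$ of $\rho_*\OO_\Gamma(tH)$ satisfies
\begin{equation}\label{eq-slope}
\deg W'\geq\frac{(t-2k+2)\ell}{k}\rk W' .
\end{equation}
By adjunction on $C\times\Lambda$, we have $\omega_{\Gamma/C}=\rho^*L\otimes\OO_\Gamma((k-2)H)$. So the dual of $\rho_*\OO_\Gamma(tH)$ is $\rho_*L'$, where $L'=\rho^*L\otimes\OO_\Gamma((k-2-t)H)$ has degree $(2k-2-t)\ell$. Let $E$ be the maximal destabilizing subsheaf of $\rho_*L'$. There is a nonzero map $\rho^*E\to L'$, and it remains nonzero on the normalization of $\Gamma$. Since we are in characteristic zero, the pullback of $E$ to the normalization is semistable. Hence $k\mu(E)\leq\deg L'$, and \eqref{eq-slope} follows.

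For $0\leq t\leq d$, let $W_t\subset W$ be the image of $x^{d-t}P_t\otimes\OO_C$, and set $W_{-1}=0$. Then $W_t/W_{t-1}$ is a quotient of
\[ (P_t\otimes\OO_C)/(J_t+xP_{t-1}\otimes\OO_C). \]
This sheaf is globally generated of rank at most $k$, and it equals $\rho_*\OO_\Gamma(tH)$ for $t\geq k-1$. The graded pieces with $t<n/4$ have nonnegative degree and total rank at most $k(n/4+1)$. The remaining pieces therefore have total rank at least $kn/5$. For these we have $t-2k+2\geq n/5$, so \eqref{eq-slope} gives
\[ \deg W\geq\frac{n\ell}{5k}\cdot\frac{kn}5=\frac{n^2\ell}{25}. \qedhere \]
\end{proof}

To produce a quotient that violates these estimates, we lift $f$ using the Chow variety $\Chow_k\subset\PP^\nu$ of $1$-cycles of degree $k$ in $\PP^n$. Its dimension is known.

\begin{theorem}[Eisenbud--Harris {\cite[Theorem 3]{EH}}]\label{thm-chow}
For $k>1$, we have
\[ \dim\Chow_k=\max\Bigl\{2k(n-1),\ \frac{k(k+3)}2+3(n-2)\Bigr\}. \]
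\end{theorem}

In particular, $\dim\Chow_k\leq2kn-2$ whenever $k+3\leq n$. This also holds for $k=1$, where $\Chow_k$ is the Grassmannian of lines. We can now prove our main estimate. Its statement does not assume \eqref{eq-assumption}.

\begin{theorem}\label{thm-contact}
Let $X\subset\PP^n$ be a very general hypersurface. Let $C$ be a smooth projective curve of genus at most $1$, and let $f\colon C\to\PP^n$ be birational onto a curve of degree $e$, with contact divisor $R$. If $\deg R>(n+10^6)e$, then $f(C)$ is a rational normal curve and $\deg R\leq(n+1)e+n-3$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop-lowdegree}, it suffices to show that \eqref{eq-assumption} is impossible. Suppose that it holds, and take $\Sigma$, $k$ and $\ell$ as above.

The Chow forms of the fibers of $\Sigma$ define a morphism $\psi\colon C\to\Chow_k\subset\PP^\nu$. The cycles meeting a fixed linear space of codimension $2$ form a hyperplane section of $\Chow_k$, and $\deg\psi^*\OO(1)=H^2\cdot\Sigma=\ell$. In particular, $\psi$ is nonconstant. We apply Proposition \ref{prop-variation} to
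\[ \phi=(f,\psi)\colon C\to\PP^n\times\PP^\nu. \]
We take $q$ to be the second projection, and $Z_0$ to be the set of pairs consisting of a cycle in $\Chow_k$ and a point of its support.

Let $\cT'$ be the image of $\cT$ in $\psi^*T_{\PP^\nu}$, and let $\cT''\subset f^*T_{\PP^n}$ be the kernel of $\cT\to\cT'$. Then $\rk\cT'\leq2kn-2$ and $\rk\cT''\leq1$. The bundles $\psi^*T_{\PP^\nu}(-1)$ and $f^*T_{\PP^n}(-1)$ are globally generated, of degrees $\ell$ and $e$. Hence
\[ \deg\cT'\leq(\rk\cT'+1)\ell\leq2kn\ell,\qquad\deg\cT''\leq2e .\]
Since $\psi$ is nonconstant, $T_C$ injects into $\cT'$. Setting $N'=\cT'/T_C$, we get an exact sequence
\[ 0\to\cT''\to N\to N'\to0 .\]
Both $N$ and $N'$ are quotients of $S_d\otimes\OO_C$ of rank at most $2kn$. Because $\deg T_C\geq0$, we have $\deg N'\leq 2kn\ell$ and $\deg N\leq2kn\ell+2e$. Lemma \ref{lem-bar} and Corollary \ref{cor-ell} then give
\begin{equation}\label{eq-final}
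\deg\overline{N'}\leq4kn\ell\leq\frac{n^2\ell}{500},\qquad\deg\overline N\leq4kn\ell+2e\leq400ke+2e .
\end{equation}

Let $w=\rk\overline{N'}$. The kernel of $\overline N\to\overline{N'}$ is a subquotient of $\cT''$, so $\rk\overline N\leq w+1$. The evaluation map $P_d\otimes\OO_C\to\OO_R(dH)$ kills $J_d$, since $\overline\Sigma$ contains the graph of $\bar f$. By Proposition \ref{prop-variation}(1), it therefore factors through $\overline N$. Taking $b=\lfloor e/(2k)\rfloor$ and using Lemma \ref{lem-upper}, we obtain
\[ ne<\deg R\leq\chi_{3b}(\overline N)+3ke\leq407ke+\frac{3e}{2k}\,w .\]
Since $407k\leq n/4$, this forces $w\geq kn/2$. Lemma \ref{lem-lower} now gives $\deg\overline{N'}\geq n^2\ell/25$. As $\ell>0$, this contradicts \eqref{eq-final}.
\end{proof}

Substituting $\deg R=de-i(f(C),X)$ gives Theorem \ref{thm-intro}(1).

\begin{remark}
Rational curves of degree $e$ in $\PP^n$ depend on $(n+1)e+n-3$ parameters, and prescribed contact orders with $X$ are expected to impose $\deg R$ conditions. So the final inequality of Theorem \ref{thm-contact} is exactly the one predicted by counting dimensions.
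\end{remark}

\section{Orbifolds and cyclic covers}\label{sec-covers}

Fix an integer $m\geq2$ and set $\kappa=(1-\frac1m)d-n-1$. Following Campana \cite{Campana}, an \emph{orbifold curve} in $(\PP^n,(1-\frac1m)X)$ is a nonconstant morphism $f'\colon C'\to\PP^n$ from a smooth projective curve, with image not contained in $X$, such that every point of $f'^*X$ has multiplicity at least $m$. We do not require $f'$ to be birational onto its image.

\begin{corollary}\label{cor-orbifold}
Let $X\subset\PP^n$ be a very general hypersurface of degree $d$, and suppose that $\kappa\geq10^6+2$. Let $C'$ be a smooth projective curve of genus at most $1$. Let $f'\colon C'\to\PP^n$ be either an orbifold curve in $(\PP^n,(1-\frac1m)X)$ or a nonconstant morphism to $X$. Then $f'(C')$ is a rational normal curve of degree at most $\frac{n-1}\kappa$.
\end{corollary}

\begin{proof}
Let $f\colon C\to\PP^n$ be the normalization of the image, let $e$ be its degree, and let $\delta$ be the degree of $C'\to C$. The genus $g$ of $C$ is at most $1$. Suppose first that $f(C)\not\subset X$, and let $i=i(f(C),X)$. There are at most $\delta de/m$ points of $C'$ over $X$, so the Riemann--Hurwitz formula gives
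\[ \delta(2g-2+i)\leq2g(C')-2+\frac{\delta de}m\leq\frac{\delta de}m .\]
Thus $i\leq de/m+2$, or equivalently
\[ \deg R\geq(n+1+\kappa)e-2 .\]
This also holds if $f(C)\subset X$, since then $\deg R=de$. The right side is greater than $(n+10^6)e$. By Theorem \ref{thm-contact}, $f(C)$ is a rational normal curve and
\[ (n+1+\kappa)e-2\leq(n+1)e+n-3. \]
Hence $\kappa e\leq n-1$.
\end{proof}

\begin{corollary}\label{cor-cyclic}
Suppose that $m$ divides $d$ and that $\kappa\geq10^6+2$. Let $Y\to\PP^n$ be the cyclic cover of degree $m$ branched along a very general hypersurface of degree $d$. Then every integral curve $\Delta\subset Y$ of geometric genus at most $1$ maps onto a rational normal curve of degree at most $\frac{n-1}\kappa$. In particular,
\[ K_Y\cdot\Delta\leq m(n-1), \]
and the union of all such curves is not Zariski dense in $Y$.
\end{corollary}

\begin{proof}
The pullback of $X$ to $Y$ is $m$ times a divisor. So the normalization of $\Delta$ either maps into $X$ or is an orbifold curve, and Corollary \ref{cor-orbifold} applies. The degree of $\Delta$ over its image is at most $m$, which gives the bound on $K_Y\cdot\Delta=\kappa H\cdot\Delta$.

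Curves of bounded degree and of geometric genus at most $1$ form finitely many families. If their union were dense, one of these families would dominate $Y$. The normal sheaf of a general member $\Delta$ would then be generically globally generated. This would give $2g(\Delta)-2\geq K_Y\cdot\Delta>0$, a contradiction.
\end{proof}

\end{document}
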